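# Exact controllability of the 1D bilinear Schrödinger equation in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a Schrödinger equation on an interval, with Dirichlet conditions and one bilinear control. Beauchard and Laurent proved that it is exactly controllable in any time near the ground state, in $H^3_{(0)}$, with $L^2$ controls.

Under the same assumption, and still in any time, we prove local exact controllability in the energy space $H^1_0$. The controls are smooth except at one instant, where their integral converges as an improper integral. The result is global in large time.

The space $H^1_0$ is optimal for every class of controls: if the dipolar moment is nonzero almost everywhere, no uniform $L^2$ limit of trajectories can leave it.

## 1 Introduction

### 1.1 Main result

The wave function of a particle confined to $(0,1)$ and driven by a real electric field $u(t)$ obeys
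$$i\partial_t\psi=-\partial_x^2\psi-u(t)\mu(x)\psi,\qquad \psi(t,0)=\psi(t,1)=0,\tag{1}$$
where $\mu\in H^3((0,1),\mathbb R)$. Let $A=-\partial_x^2$, with domain $H^2\cap H^1_0$, eigenvalues $\lambda_k=(k\pi)^2$ and eigenfunctions $\varphi_k=\sqrt2\sin(k\pi x)$. The ground state is $\psi_1(t)=e^{-i\lambda_1t}\varphi_1$. We write $\mathcal S$ for the unit sphere of $L^2$ and $\|y\|_s=\|A^{s/2}y\|_{L^2}$.

Beauchard and Laurent [4, Theorem 1] assume that
$$\exists c>0,\qquad |\langle\mu\varphi_1,\varphi_k\rangle|\ge c/k^3\quad\text{for all }k\ge1,\tag{2}$$
which holds for $\mu=x^2$. They prove that, for any $T>0$, the states reached from $\varphi_1$ with $L^2$ controls cover a neighbourhood of $\psi_1(T)$ in $\mathcal S\cap H^3_{(0)}$, where $H^3_{(0)}=D(A^{3/2})$. Such controls reach nothing outside $H^3_{(0)}$. We ask what can be reached when no class of controls is imposed.

Suppose that $u$ is locally integrable outside a finite set. A *solution* is a function $\psi\in C^0([0,T],L^2)$ that solves (1), in the usual weak sense, on every compact interval avoiding this set. The $L^2$ distance between two solutions is constant, so $\psi(0)$ determines $\psi$.

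**Theorem 1.** *Assume (2), and let $T>0$ and $\theta\in(0,1)$. There is $\delta>0$ such that, for every $\psi_f\in\mathcal S\cap H^1_0$ with $\|\psi_f-\psi_1(T)\|_1<\delta$, there are a control $u\in C^\infty((0,T],\mathbb R)$ and a solution $\psi\in C^0([0,T],H^1_0)$ of (1) with*
$$\psi(0)=\varphi_1,\qquad\psi(T)=\psi_f.$$
*The integral of $u$ converges at $0$ as an improper integral, and*
$$\sup_{t\le T}\Big|\int_0^tu\Big|\le\|\psi_f-\psi_1(T)\|_1^{1-\theta}.$$

**Remark 1.** A singular instant is unavoidable, because $L^1$ controls preserve $D(A)$. Unlike [4], we do not obtain a control that depends smoothly on the target.

### 1.2 A nonlinear proof

Set $v'=u$ and $\psi=e^{iv\mu}\phi$. This classical change of gauge (see for instance [5]) gives
$$i\phi_t=A\phi+vB\phi+v^2W\phi,\qquad B=-i(2\mu'\partial_x+\mu''),\quad W=(\mu')^2.\tag{3}$$
We show that (3) is well posed in $H^1_0$ for continuous $v$. Two obstacles prevent us from using the inverse mapping theorem.

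First, $B$ loses a derivative. Second, by duality, controlling the linearized system in $H^1_0$ with bounded $v$ requires the $L^1$ and $L^2$ norms of the sums $\sum c_ke^{ik^2t}$ to be equivalent. This is a weak form of Rudin's $\Lambda(p)$ problem for the squares [21], which is open to our knowledge (see [14] for recent progress).

We therefore use the linearized system only up to a frequency that is polynomial in the inverse of the error. At higher frequencies we alternate two actions. A very small random control prevents the boundary trace of the solution from concentrating in time. A bounded feedback then extracts energy through this trace. Many frequency bands are treated at once, and a stopping rule keeps the total control small.

### 1.3 Additional results

#### 1.3.1 Optimality of the energy space

**Theorem 2.** *Let $\mu\in H^3((0,1),\mathbb R)$. Let $\psi$ be a limit in $C^0([0,T],L^2)$ of solutions of (1) with $L^1$ controls, and suppose that $\mu\psi(t)\ne0$ for every $t$. If $\psi(0)\in H^1_0$, then $\psi\in C^0([0,T],H^1_0)$.*

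No bound on the controls is assumed. Every solution in the sense of Section 1.1 is such a limit: replace $u$ by $0$ near the singular instants. The condition $\mu\psi(t)\neq0$ holds on all of $\mathcal S$ if $\mu\ne0$ almost everywhere. Under (2), it holds in an $L^2$ neighbourhood of the ground state.

#### 1.3.2 Global controllability

**Theorem 3.** *Assume (2). Any two states of $\mathcal S\cap H^1_0$ are joined, in some time $T$, by a solution $\psi\in C^0([0,T],H^1_0)$ whose control is smooth except at one instant and has a continuous primitive.*

Thus, if (2) holds and $\mu\neq0$ almost everywhere, **the set reachable from the ground state is exactly $\mathcal S\cap H^1_0$.**

**Remark 2.** Under (2) alone, the time in Theorem 3 cannot be arbitrarily small. The Baire argument of [4, Appendix A] gives moments $\mu$ that satisfy (2) and are constant on a small interior interval. If $\chi$ is smooth and supported in this interval, then $|\langle\psi(t),\chi\rangle|$ is Lipschitz with constant $\|\chi''\|_{L^2}$, whatever the control.

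### 1.4 A brief bibliography

#### 1.4.1 Previous results

Ball, Marsden and Slemrod [2] found an obstruction to exact controllability in the spaces preserved by $\mu$. Boussaïd, Caponigro and Chambrion [8] extended it to controls that are measures.

Positive results began with Beauchard [3]. The local theorem of [4] was followed by global results in large time, such as those of Morancey and Nersesyan [19] and Duca [15]. Bournissou [7] estimated the control in several norms simultaneously. In these works the states lie in $H^3_{(0)}$ or in a smaller space.

The closest results at low regularity use a singular $\mu$. Boussaïd and Duca [9] prove local controllability in $H^1_0$ for discontinuous moments with $|\langle\mu\varphi_1,\varphi_k\rangle|\ge c/k$, a condition that no $\mu\in H^3$ satisfies. On the circle, Buffe, Duca and Robert [10] and Nersesyan [20] obtain small-time global results with five controls, two of which have singular potentials. Here the system is that of [4], unchanged.

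#### 1.4.2 Origin of the tools

The trace estimate of Lemma 1 is the multiplier method, as in Machtyngier [18]. Iteration on shrinking time intervals was used for bilinear parabolic equations in [1]. The combination of randomness, truncation and iteration is inspired by de Leeuw, Kahane and Katznelson [13]. Section 4 follows the resonant averaging and Lie algebra methods of [6, 12].

### 1.5 Structure of this article

Theorems 1, 2 and 3 are proved in Sections 2, 3 and 4. Section 5 lists open problems. The Appendix contains the facts we need about trigonometric sums.

### 1.6 Notations

The norm of $L^2$ or $\ell^2$ is $\|\cdot\|$. Constants $c,C>0$ may depend on $\mu$. Controls are real. The projection on the modes $k\in\mathcal K$ is $\Pi_{\mathcal K}$. We set
$$\mu_{kj}=\langle\mu\varphi_j,\varphi_k\rangle,\qquad\omega_{kj}=\lambda_k-\lambda_j,\qquad\omega_k=\omega_{k1},$$
so that $\langle B\varphi_j,\varphi_k\rangle=i\omega_{kj}\mu_{kj}$.

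We have $\mu_{kj}=c_{k-j}-c_{k+j}$, where
$$c_n=\int_0^1\mu\cos(n\pi x)\,dx=\frac{(-1)^n\mu'(1)-\mu'(0)}{\pi^2n^2}+o(n^{-3}).$$
Hence (2) forces $\mu'(1)\ne\pm\mu'(0)$, and there is $n_0$ such that
$$|\mu_{kj}|\le\frac C{|k-j|^2}\quad(k\ne j),\qquad|\mu_{kj}|\ge\frac c{|k-j|^2}\quad(n_0\le|k-j|\le k/n_0).\tag{4}$$

Fix an even $\rho\in C_c^\infty(-1,1)$ with $\rho\ge0$ and $\int\rho=1$, and let $\rho_\Lambda(t)=\Lambda\rho(\Lambda t)$. Let $F=\rho_{\Lambda'}-\rho_\Lambda$ with $\Lambda<\Lambda'$. If $|f|\le1$ has compact support, then $h=F*f$ has zero mean and
$$|h|\le2,\qquad|h'|\le C\Lambda',\qquad\Big|\int_{-\infty}^th\Big|\le C/\Lambda.\tag{5}$$

## 2 Local controllability in the energy space

In this section, time intervals have length at most $1$. Assumption (2) is in force from Section 2.2 on. Statements made from the initial time $0$ apply from any initial time, after multiplication by a constant phase.

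### 2.1 Well posedness of the Cauchy problem

For $y\in D(A)$, let $[y]=\|y\|_1+|y'(0)|+|y'(1)|$. For $f,g\in D(A)$, integration by parts gives
$$\mathcal C(f,g):=\langle Bf,Ag\rangle-\langle Af,Bg\rangle=2i\,\mu'f'\bar g'\Big|_0^1-i\int_0^1\big(4\mu''f'\bar g'+\mu'''(f\bar g)'\big).$$
Therefore $|\mathcal C(f,g)|\le C[f][g]$.

On $X(I)=C^0(I,D(A))\cap C^1(I,L^2)$ we use the norm
$$\|y\|_X=\sup_I\big(\|y\|_1+\|iy_t-Ay\|\big).$$
A bounded function of $A$ acts on $X(I)$ with norm at most its supremum. A solution of (3) is called *regular* if $v$ is smooth and the initial state is in $D(A)$. It then belongs to $X(I)$.

**Lemma 1.** *Let $I=[t_0,t_1]$, let $y,y_1,y_2\in X(I)$, and let $w\in C^1(I)$ vanish at $t_0$. Then*
$$\int_I[y]^2\le C\sup_I\|y\|_1\,\Big(|I|\,\|y\|_X+\sup_I\|y\|\Big),\tag{6}$$
$$\int_I[y]^2\le C|I|^{1/2}\|y\|_X^2,\tag{7}$$
$$\Big|\int_Iw'\langle By_1,y_2\rangle\Big|\le C\|w\|_\infty\|y_1\|_X\Big(|I|^{1/2}\|y_2\|_X+\|y_2(t_1)\|\Big).\tag{8}$$

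**Proof of Lemma 1.** With $f=iy_t-Ay$, we have
$$\frac d{dt}\operatorname{Im}\int_0^1(2x-1)\bar yy_x=-|y_x(0)|^2-|y_x(1)|^2+4\|y\|_1^2+2\operatorname{Re}\langle f,(2x-1)y_x+y\rangle.$$
This gives (6).

For (7), split $y$ at the mode $K=|I|^{-1/2}$. The low part satisfies $[y]^2\le CK\|y\|_1^2$. For the high part, use (6) and $\|y\|\le\|y\|_1/K$.

Finally,
$$\frac d{dt}\langle By_1,y_2\rangle=i\,\mathcal C(y_1,y_2)+O(\|y_1\|_X\|y_2\|_X).$$
An integration by parts in time and (7) give (8). $\square$

**Proposition 1.** *(a) There is $\varepsilon_0>0$ such that, if $\|v\|_\infty\le\varepsilon_0$, regular solutions of (3) satisfy, for all $s,t\in I$,*
$$\|\phi\|_X\le C\|\phi(s)\|_1,\qquad\|\phi(t)\|_{\pm1}\le(1+C\|v\|_\infty)\|\phi(s)\|_{\pm1}.\tag{9}$$

*(b) Suppose that the primitives of $u_n\in L^1(0,T)$ converge uniformly and that $\psi^n(0)$ converges in $L^2$. Then the solutions $\psi^n$ of (1) converge in $C^0([0,T],L^2)$. If the limit satisfies $\psi(0)\in H^1_0$, then $\psi\in C^0([0,T],H^1_0)$.*

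**Proof of Proposition 1.** (a) The equation gives $\|\phi\|_X\le C\sup\|\phi\|_1$ and
$$\frac d{dt}\|\phi\|_1^2=-iv\,\mathcal C(\phi,\phi)+O(v^2\|\phi\|_1^2).$$
By (7), $\|\phi\|_1^2$ varies by at most $C\|v\|_\infty\sup\|\phi\|_1^2$. This gives the bounds in $H^1_0$. The bound in $H^{-1}$ follows by duality, since the propagator is unitary in $L^2$.

(b) By density, the second bound in (9) holds for $L^1$ controls and $H^1_0$ data. Subtracting a constant from $v_n$ does not change $\psi^n$. After subdividing $[0,T]$, we may thus assume $\|v_n\|_\infty\le\varepsilon_0$.

For a common initial state $\phi_0\in H^1_0$, Duhamel's formula gives
$$\|\phi^n-\phi^m\|\le C\|v_n-v_m\|_\infty\|\phi_0\|_1.$$
Unitarity extends the convergence to initial states that converge in $L^2$.

If $\psi(0)\in H^1_0$, the limit is bounded and weakly continuous in $H^1_0$. For $t$ near $s$, (9) gives in the limit
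$$\|\psi(t)\|_1\le\Big(1+C\sup_{[s,t]}|v-v(s)|\Big)\|\psi(s)\|_1,\qquad v=\lim v_n.$$
Strong continuity follows. $\square$

### 2.2 Energy estimates

Let $z=\phi-\psi_1$. For $M\ge0$, the energy above the frequency $M$ is
$$E_M(t)=\sum_k\frac{k^2}{k^2+M^2}\,\lambda_k|\langle z(t),\varphi_k\rangle|^2=\langle A(1-S)z,z\rangle,$$
where $S=\Lambda(\Lambda+A)^{-1}$ and $\Lambda=\pi^2M^2$. It decreases with $M$, and $E_0=\|z\|_1^2$. Set
$$L_0y=-2\langle Ay,B\varphi_1\rangle,\qquad g_M(t)=\operatorname{Im}\big(e^{i\lambda_1t}L_0(1-S)z(t)\big).$$
Since $B\varphi_1\in H^1$, we have $|L_0y|\le C[y]$. Moreover $L_0\varphi_1=0$, and (2) gives $|L_0\varphi_k|\ge ck$ for $k\ge2$.

**Lemma 2.** *Let $\phi$ be a regular solution on $[0,\tau]$ with $\|z(0)\|_1+\|v\|_\infty\le\varepsilon$, where $\varepsilon$ is small enough. Then $\|z\|_X\le C\varepsilon$ and, uniformly in $M\geq 0$,*
$$E_M(t)-E_M(s)=\int_s^tvg_M+O(\varepsilon^3),\tag{10}$$
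$$|E_M(t)-E_M(s)|\le C|t-s|^{1/2}.\tag{11}$$
*If $v\in C_c^\infty(0,\tau)$ and $M\ge1$, then*
$$\Big|\int_0^\tau vg_M\Big|\le C\varepsilon\|v'\|_\infty M^{-2}+C\varepsilon^2M^{-1/2}.\tag{12}$$

**Proof of Lemma 2.** We have $iz_t=Az+f$, where $f=vB\psi_1+vBz+v^2W\phi$ satisfies $\|f\|\le C\varepsilon$. The identities $A(1-S)=A-\Lambda+\Lambda S$ and $\Lambda z=(\Lambda+A)Sz$, with the symmetry of $B$, give
$$E_M'=vg_M-iv\,\mathcal C(z,z)+iv\,\mathcal C(Sz,Sz)+O(v^2\|z\|_1).$$
For $M=0$, (7) then yields
$$\|z\|_X^2\le C\big(\varepsilon^2+\varepsilon\|z\|_X+\varepsilon\|z\|_X^2\big).$$
So $\|z\|_X\le C\varepsilon$, and (10) and (11) follow from (7).

Let $h$ be smooth with compact support. Writing $AY=iY_t-(iY_t-AY)$ and integrating by parts, we get
$$\Big|\int he^{i\lambda_1t}L_0(AY)\Big|\le C\int\Big((|h|+|h'|)[Y]+|h|\,[iY_t-AY]\Big).\tag{13}$$
Take $h=v$ and $Y=(\Lambda+A)^{-1}z$. Then $AY=(1-S)z$ and $\|Y\|_X\le C\varepsilon M^{-2}$. The Cauchy–Schwarz inequality gives $[(\Lambda+A)^{-1}f]\le CM^{-1/2}\|f\|$. This proves (12). $\square$

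### 2.3 Control of the low frequencies

It suffices to prove Theorem 1 for $\theta\le1/100$. We fix such a $\theta$ and set, for small $\delta$,
$$\varepsilon=\delta^{1-\theta},\qquad T_\delta=|\log\delta|^{-1/3}.$$

**Proposition 2.** *Fix an integer $l_*\ge1$. Let $\delta$ be small enough and $M=\delta^{-l_*/10}$. Suppose that $\phi(0)\in D(A)$, $\|z(0)\|_1\le2\delta$ and $E_M(0)\le\delta^{2+\theta/3}$. Then there is $v\in C_c^\infty(0,T_\delta)$ with $|v|\le\varepsilon$ and*
$$\|\Pi_{[2,\infty)}z(T_\delta)\|_1\le C\delta^{1+\theta/6}.$$

**Proof of Proposition 2.** Let $K_l=\delta^{-l/10}$. Cut $[0,T_\delta]$ into equal intervals $I_0,\dots,I_{l_*-1}$. On $I_l=[s,s']$ we remove the modes in $(K_l,K_{l+1}]$. Assume inductively that $\|z(s)\|_1\le\delta^{1-o(1)}$ as $\delta\to0$.

*First step: the linearized system.* Let $i\zeta_t=A\zeta+vB\psi_1$ with $\zeta(s)=z(s)$. Then
$$\frac d{dt}\big(e^{i\lambda_kt}\langle\zeta,\varphi_k\rangle\big)=\omega_k\mu_{k1}\,v\,e^{i\omega_kt},$$
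and $|\omega_k\mu_{k1}|\ge c/k$ for $k\ge2$. We prescribe the moments $\int ve^{i\omega_kt}$ for $2\le k\le K_{l+2}$. For $k\in(K_l,K_{l+1}]$ they are chosen so that $\langle\zeta(s'),\varphi_k\rangle=0$, and the others are zero. Their $\ell^2$ norm is at most $C\|z(s)\|_1$.

Take $F=\rho_{\Lambda'}-\rho_\Lambda$ with $\Lambda'=C_1K_{l+1}^2$ and $\Lambda=K_l^2/C_1$. When $l=0$, take $F=\rho_{\Lambda'}$ instead. For large $C_1$, we have $|\widehat F(\omega_k)|\ge1/2$ for $k\in(K_l,K_{l+1}]$.

By Lemma 4, the moments are realized by $v=F*\tilde v$, where $\tilde v$ is supported in the middle half of $I_l$ and $|\tilde v|\le\delta^{1-o(1)}$. Hence $v\in C_c^\infty(s,s')$ and
$$|v|\le\delta^{1-o(1)},\qquad|v'|\le\varepsilon K_{l+1}^2,\qquad\Big|\int_s^tv\Big|\le\varepsilon K_l^{-2}.$$
Lemma 2 propagates the induction hypothesis.

*Second step: the errors.* Let $y$ be a free solution with modes at most $K_{l+2}$ and $\|y\|_{-1}=1$. Then
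$$\langle z-\zeta,y\rangle(s')=-i\int_{I_l}\big(v\langle Bz,y\rangle+v^2\langle W\phi,y\rangle\big).$$
By (8) and duality,
$$\|\Pi_{[1,K_{l+2}]}(z-\zeta)(s')\|_1\le C\varepsilon^2(K_{l+2}/K_l)^2\le\delta^{3/2}.$$
By (10) and (12), each $E_{M'}$ with $M'\ge K_{l+2}$ increases over $I_l$ by at most $C\varepsilon^2\delta^{1/10}\le\delta^{2+1/20}$.

*Third step: conclusion.* At the final time, the modes in $[2,M]$ have $H^1_0$ norm $O(\delta^{3/2})$. At the start of the last interval, we still have $E_M\le2\delta^{2+\theta/3}$. On that interval, the first error estimate controls the modes in $(M,K_{l_*+1}]$, and the second controls the modes above $K_{l_*+1}$. $\square$

### 2.4 Randomization of a frequency band

For a small absolute constant $\kappa>0$ and large $N$, set
$$R=N^\kappa,\qquad\mathcal K_l=[NR^{-l},NR^{1+l}],\qquad\Pi_l=\Pi_{\mathcal K_l},\qquad\mathcal Tx(t)=\sum_kx_ke^{-i\omega_kt}.$$

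**Proposition 3.** *If $\kappa$ is small enough, the following holds for large $N$. Let $[t_0,t_1]$ and $J$ be intervals with lengths in $[R^{-41},1]$. Let $\phi(t_0)\in D(A)$ satisfy $\|\phi(t_0)\|_1\le10$, and let $a_k\in\mathbb C$ satisfy $|a_k|\le k$. Then there is $\nu\in C_c^\infty(t_0,t_1)$ with zero mean and*
$$|\nu|\le N^{-1/3},\qquad|\nu'|\le N,\qquad\Big|\int_{t_0}^t\nu\Big|\le N^{-1},\tag{14}$$
*such that, for the solution of (3) with $v=\nu$, the vector $x=\big(a_ke^{i\lambda_kt_1}\langle\phi(t_1),\varphi_k\rangle\big)_{k\in\mathcal K_4}$ satisfies*
$$\frac1{|J|}\int_J|\operatorname{Im}\mathcal Tx|\ge c\|x\|-\frac CR.$$

**Proof of Proposition 3.** We write $U\lessapprox U'$ if $U\le R^CU'$ for large $N$, with an absolute exponent $C$ that does not depend on $\kappa$. The constant $\kappa$ is chosen so small that the finitely many factors $R^C$ below are absorbed by the fixed powers of $N$ they are compared with. A quantity is *negligible* if it is $O(N^{-r})$ for every $r$. We may take $[t_0,t_1]=[0,\tau]$.

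*First step: a random control.* Set
$$n=N^{1/100},\qquad\Omega=Nn,\qquad Q=\lceil n^{1/2}\rceil,\qquad b^2=R^{17}n^3\Omega/\tau.$$
Let $P$ be a multiple of $Q$ in $[N^{9/10},2N^{9/10}]$. Cut $[0,\tau]$ into $P$ cells of length $\ell=\tau/P$, and group them into $Q$ equal blocks of consecutive cells. Then
$$\beta:=b\ell\lessapprox N^{-0.38},\qquad\ell\Omega\ge\ell NR^{-5}\ge N^{1/20}.$$

Fix a real $\chi\in C_c^\infty(0,1)$ with $\int\chi^2=1$. In (1), take
$$u=\sum_{p=0}^{P-1}u_p,\qquad u_p(t)=b\,\chi(t/\ell-p)\cos(\Omega\xi_pt+\vartheta_p).$$
All the variables $\xi_p,\vartheta_p$ are independent. The $\vartheta_p$ are uniform on $[0,2\pi]$, and the $\xi_p$ have a fixed smooth density $\varrho$ supported in $[1,2]$.

Repeated integration by parts shows that $\int u_p$ and $\int tu_p$ are negligible. It also shows that the first and second primitives of $u$ are $O(b/\Omega)$ and $O(b/\Omega^2)$. A negligible correction of $u$ therefore makes $\nu=\int_0^tu$ compactly supported, with zero mean, and (14) holds. This correction changes $x$ negligibly, so we ignore it.

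The function $\Gamma(s)=\mathbb E\cos(\xi_ps)$ is in the Schwartz class, and
$$\mathbb E\,u_p(t)u_p(s)=\tfrac12b^2\chi(t/\ell-p)\chi(s/\ell-p)\Gamma(\Omega(t-s)).\tag{15}$$
By Schur's test, for deterministic $f$,
$$\mathbb E\Big|\int u_pf\Big|^2\lessapprox n^3\int_{p\ell}^{(p+1)\ell}|f|^2.\tag{16}$$

The sequence $y(t)=(ke^{i\lambda_kt}\langle\psi(t),\varphi_k\rangle)_k$ satisfies $\|y(t)\|\le C$, by (9). It solves
$$y'=iu\,m(t)y,\qquad m(t)_{kj}=\frac kj\,\mu_{kj}e^{i\omega_{kj}t}.$$
The matrices $m(t)$ are uniformly bounded on $\ell^2$, because $\mu$ acts boundedly on $H^1_0$. With $y^p=y(p\ell)$, we obtain
$$y^{p+1}=\big(1+K_p+K_p'+O(\beta^3)\big)y^p,\tag{17}$$
where
$$K_p=i\int u_p\,m,\qquad K_p'=-\iint_{s<t}u_p(t)u_p(s)\,m(t)m(s).$$
Here $\mathbb EK_p=0$, $\|K_p\|\le C\beta$ and $\|K_p'\|\le C\beta^2$.

*Second step: the first order term.* Call $(k,j)$ *resonant* if $k\in\mathcal K_5$ and $\Omega/2\le|\omega_{kj}|\le3\Omega$. The Fourier transform of $u_p$ is negligible outside this range of frequencies. The rows of $m$ are bounded in $\ell^2$, and $\mathcal K_5$ contains at most $N^2$ indices. So, up to a negligible operator, $\Pi_5K_p$ has only resonant entries.

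For a resonant pair, $|k-j|$ is comparable to $\Omega/k$. By (4), $|m_{kj}|\lessapprox n^{-2}$. Each $j$ belongs to $\lessapprox n$ resonant pairs, and $\Pi_4K_p(1-\Pi_5)$ is negligible.

Within one row, the resonant frequencies are separated by much more than $1/\ell$. So (16) and Ingham's inequality give, for deterministic $y$,
$$\mathbb E\|\Pi_5K_py\|^2\lessapprox n^3\ell\cdot n^{-4}\cdot n\,\|y\|^2\le\|y\|^2/P.\tag{18}$$
If we sum (16) over all cells and use Lemma 3 instead, we get, for deterministic $y$ and $\zeta$,
$$\sum_p\mathbb E|\langle\Pi_5K_py,\zeta\rangle|^2\lessapprox n^3\cdot n^{-4}\,\|y\|^2\|\zeta\|^2.\tag{19}$$

*Third step: the mean of the second order term.* The $(k,k')$ entry of $m(t)m(t-\sigma)$ equals $e^{i\omega_{kk'}t}$ times that of $m(0)m(-\sigma)$. For $k\in\mathcal K_5$ and $k'\ne k$, we have $\ell|\omega_{kk'}|\ge N^{1/20}$. Using (15) and integrating first in $t$, we find
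$$\Pi_5(1+\mathbb EK_p')=D\,\Pi_5+\text{negligible}.$$
The matrix $D=\operatorname{diag}(d_k)_{k\in\mathcal K_5}$ does not depend on $p$, and
$$1-d_k=\frac{R^{17}n^3}{2P}\Big(\sum_j\mu_{kj}^2\,G(\omega_{kj}/\Omega)+O\big((\ell\Omega)^{-1}\big)\Big),\qquad G(\xi)=\int_0^\infty\Gamma(s)e^{i\xi s}ds.$$
Note that $(\ell\Omega)^{-1}\le n^{-5}$.

Since $\operatorname{Re}G(\xi)=\frac\pi2\varrho(|\xi|)\ge0$, the lower bound in (4) shows that the sum has real part at least $c(k/\Omega)^3\ge cn^{-3}R^{-15}$.

Since $\operatorname{Im}G$ is smooth, odd and bounded, we have $G(\xi)=G'(0)\xi+O(\min(|\xi|,|\xi|^3))$. The linear term contributes $O(1/\Omega)$, by the Thomas–Reiche–Kuhn sum rule
$$\sum_j\mu_{kj}^2\,\omega_{jk}=\|\mu\varphi_k\|_1^2-\lambda_k\|\mu\varphi_k\|^2=\|\mu'\varphi_k\|^2.$$
For the remainder, use the cubic bound when $|j-k|\le k$ and the linear bound otherwise. By (4), it contributes at most $C(k/\Omega)^3\log k+C/\Omega\lessapprox n^{-3}$.

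Thus $\operatorname{Re}(1-d_k)\ge cR^2/P$ and $|1-d_k|\lessapprox1/P$. Consequently,
$$\|D\|\le1-R/P,\qquad\|1-D\|\lessapprox1/P.\tag{20}$$

*Fourth step: approximation by a martingale.* By (17), for $p\le p'$,
$$\Pi_5y^{p'}=D^{p'-p}\Pi_5y^p+\sum_{p\le r<p'}D^{p'-1-r}\Pi_5K_ry^r+\mathcal E.\tag{21}$$
The terms $(K_r'-\mathbb EK_r')y^r$ are martingale differences, so
$$\mathbb E\|\mathcal E\|^2\le C(P\beta^4+P^2\beta^6)\le1/Q.$$
Let $p^-$ be the first cell of the block containing $p$. From (18), (20) and (21),
$$\mathbb E\|\Pi_5(y^p-y^{p^-})\|^2\lessapprox1/Q.\tag{22}$$

We have $x=\mathsf a\,y^P$, where $\mathsf a=\operatorname{diag}(a_k/k)\Pi_4$. Define
$$x'=\sum_{q=1}^Q\Delta_q,\qquad\Delta_q=\sum_{p\text{ in block }q}\mathsf a\,D^{P-1-p^-}\Pi_5K_p\,y^{p^-}.$$
Compare this with (21) between $0$ and $P$. The operator $D^P$ is negligible, by (20). The two sums differ by $P$ martingale differences, each of mean square $\lessapprox1/(PQ)$, by (18), (20) and (22). Therefore
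$$\mathbb E\|x-x'\|^2\lessapprox1/Q.\tag{23}$$

*Fifth step: the fourth moment.* Let $\mathbb E_q$ be the expectation conditional on the blocks before block $q$. Set
$$\Sigma=\sum_q\mathbb E_q(\Delta_q\Delta_q^*),\qquad V_q=\mathbb E_q\|\Delta_q\|^2,\qquad V=\sum_qV_q=\operatorname{tr}\Sigma.$$
Conditionally, $\Delta_q$ is a sum of independent centred vectors. So (18) and (19) give, almost surely,
$$V\lessapprox1,\qquad\|\Sigma\|\lessapprox Q/n\lessapprox1/Q,\qquad\mathbb E_q\|\Delta_q\|^4\lessapprox Q^{-2}+P\beta^4\lessapprox Q^{-2}.$$
In particular, $\sum_{k,k'}|\Sigma_{kk'}|^2\le\|\Sigma\|V\lessapprox1/Q$.

For scalar martingale differences $f_q$, Burkholder's inequality [11, Theorem 21.1] gives
$$\mathbb E\Big|\sum f_q\Big|^4\le C\,\mathbb E\Big(\sum\mathbb E_q|f_q|^2\Big)^2+C\sum\mathbb E|f_q|^4.$$
Apply it to $f_q=\mathcal T\Delta_q(t)$, for which
$$\sum_q\mathbb E_q|f_q|^2=V+\sum_{k\ne k'}\Sigma_{kk'}e^{-i\omega_{kk'}t}.$$
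Averaging over $J$ and using both parts of Lemma 3, we obtain
$$\mathbb E\,\frac1{|J|}\int_J|\mathcal Tx'|^4\le C\,\mathbb EV^2+R^C/Q.$$
Now $V^2\le2\sum_qV_q\sum_{q'\ge q}V_{q'}$ and $\mathbb E_q\sum_{q'\ge q}V_{q'}\le\mathbb E_q\|x'\|^2$. Hence $\mathbb EV^2\le2\,\mathbb E(V\|x'\|^2)$. With (23) and $V\lessapprox1$, this gives
$$\mathbb EV^2\le16\,\mathbb E\|x\|^4+R^C/Q.$$

*Sixth step: conclusion.* By these bounds and (23), some realization satisfies
$$\frac1{|J|}\int_J|\mathcal Tx'|^4+Q^{1/2}\|x-x'\|^2\le C\|x\|^4+R^CQ^{-1/2}.$$
We may assume $\|x\|\ge1/R$, since otherwise there is nothing to prove. As $\|x\|\le C$ and $\kappa$ is small, we get
$$\|x-x'\|\le R^{-2},\qquad\frac1{|J|}\int_J|\mathcal Tx'|^4\le C\|x'\|^4.$$
By Ingham's inequality, $|J|^{-1}\int_J|\operatorname{Im}\mathcal T\zeta|^2$ is comparable to $\|\zeta\|^2$ for every $\zeta$ supported in $\mathcal K_4$. Hölder's inequality then gives $|J|^{-1}\int_J|\operatorname{Im}\mathcal Tx'|\ge c\|x'\|$. Replacing $x'$ by $x$ costs $O(R^{-2})$. $\square$

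From now on $\kappa$ is fixed, with $\kappa\le1/200$.

### 2.5 Damping of a frequency band

Define $e(t)\ge0$ by $e^2=E_N-E_{NR}$. The next result removes energy from this band, even when slower and faster controls act at the same time.

**Proposition 4.** *There is $\varepsilon_1>0$ such that the following holds for large $N$. Let $I=[t_0,t_0+\tau]$ with $R^{-40}/2<\tau\le R^{-40}$. Let $\phi(t_0)\in D(A)$, $a\in\mathbb R$ and $\alpha\ge0$ be given, with $\|z(t_0)\|_1,|a|,\alpha\le\varepsilon_1$. There is a smooth $v_I$, compactly supported in the interior of $I$, with zero mean and*
$$|v_I|\le2\alpha+N^{-1/3},\qquad|v_I'|\le N^3,\qquad\Big|\int_{t_0}^tv_I\Big|\le N^{-1},\tag{24}$$
*which has the following property. If $v=v_-+v_I+v_+$, where $v_\pm$ are smooth and*
$$|v|\le\varepsilon_1,\qquad v_-(t_0)=a,\qquad|v_-'|\le R,\qquad\Big|\int_{t_0}^tv_+\Big|\le N^{-2}\quad\text{on }I,$$
*then the solution of (3) satisfies*
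$$\int_Iv_I\,g_0\le-c\,\alpha\,\tau\,e(t_0)+C\tau/R.$$

**Proof of Proposition 4.** *First step: choice of $v_I$.* The function $\tilde\phi=e^{ia\mu}\phi$ solves (3) with the control $v-a$, and $\|\tilde\phi\|_X\le C$. We have
$$g_0=\operatorname{Im}\big(e^{i\lambda_1t}L\tilde\phi\big),\qquad Ly:=L_0(e^{-ia\mu}y).$$
For small $\varepsilon_1$, we still have $|Ly|\le C[y]$, and $|L\varphi_k|\ge ck$ for $k\ge2$.

Let $t_1$ be the midpoint of $I$, and let $J$ be the middle half of $[t_1,t_0+\tau]$. Take $F=\rho_{\Lambda'}-\rho_\Lambda$ with $\Lambda=N^2R^{-6}$ and $\Lambda'=N^2R^8$. Then $|\widehat F(\omega_k)|\ge1/2$ for $k\in\mathcal K_2$.

Apply Proposition 3 to the initial state $\tilde\phi(t_0)$, with $a_k$ equal to a small fixed multiple of $\widehat F(\omega_k)L\varphi_k$. Let $\nu$ be the resulting control, extended by zero, and let $\phi^\circ$ be the corresponding solution on $I$. Set
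$$g^\circ=\operatorname{Im}\big(e^{i\lambda_1t}L\Pi_4\phi^\circ\big),\qquad h=-\alpha\,F*\big(\mathbf 1_J\operatorname{sign}(F*g^\circ)\big),\qquad v_I=\nu+h.$$
The functions $\nu$ and $h$ are supported in different halves of $I$, so (24) follows from (5) and (14). Since $F$ is even and $\phi^\circ$ evolves freely after $t_1$, Proposition 3 gives
$$\int_Ihg^\circ=-\alpha\int_J|F*g^\circ|\le-c\,\alpha\tau\|\Pi_2\phi^\circ(t_1)\|_1+C\tau/R.\tag{25}$$
Also, by (7), $|\int\nu g_0|\le CN^{-1/3}\le\tau/R$.

*Second step: we prove that*
$$\sup_I\|\Pi_4(\tilde\phi-\phi^\circ)\|_1\le CR^{-4}.\tag{26}$$
Let $\phi^\sharp$ solve (3) with the control $v-v_-$ and the initial state $\tilde\phi(t_0)$. The function $e^{iv_-\mu}\phi$ solves the same equation with the additional potential $-v_-'\mu$. Since $|v_--a|\le R\tau$, Duhamel's formula and (9) give $\|\tilde\phi-\phi^\sharp\|_1\le CR\tau$.

Fix $t\in I$. Let $y$ solve (3) with the control $\nu$, where $y(t)$ is in the range of $\Pi_4$ and $\|y(t)\|_{-1}=1$. Then $\|y(t)\|\le CNR^5$. By (9), $\|y\|_X\le CN^2R^{10}$ and $\sup\|y\|_{-1}\le C$. With $w(s)=\int_{t_0}^s(h+v_+)$, we have
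$$\langle\phi^\sharp-\phi^\circ,y\rangle(t)=-i\int_{t_0}^tw'\langle B\phi^\sharp,y\rangle+O(\tau).$$
Since $|w|\le CR^6N^{-2}$ and $\tau^{1/2}\le R^{-20}$, (8) bounds this by $CR^{-4}$. This proves (26).

*Third step: we prove that $|\int h(g_0-g^\circ)|\le C\tau R^{-2}$.* We split $\tilde\phi$ into three frequency ranges.

In $\mathcal K_4$, apply (6) to $r=\Pi_4(\tilde\phi-\phi^\circ)$. We have (26), $\|r\|_X\le C$ and $\|r\|\le C/N$. This gives $\int_I[r]\le C\tau R^{-2}$.

Let $y$ be the part of $\tilde\phi$ below $K=NR^{-4}$. By (6), $\int_I[Ay]\le C\tau K^2$. Moreover $[y]+[iy_t-Ay]\le CK^{3/2}$. Integrating by parts against the primitive of $h$, we get
$$\Big|\int he^{i\lambda_1t}Ly\Big|\le\frac C\Lambda\int_I\big([y]+[y_t]\big)\le C\tau R^{-2}.$$

Finally, let $y$ be the part of $\tilde\phi$ above $K=NR^5$, and let $Y=A^{-1}y$. By (6), $\int_I[Y]\le C\tau K^{-2}$. Moreover $[iY_t-AY]\le CK^{-1/2}$. So (13), with $L$ in place of $L_0$, bounds this contribution by $C\tau(\Lambda'K^{-2}+K^{-1/2})\le C\tau R^{-2}$.

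*Fourth step: conclusion.* The weight that defines $e^2$ is at most $1$, and at most $R^{-2}$ outside $\mathcal K_1$. With (11), this gives
$$e(t_0)\le\|\Pi_1\phi(t_1)\|_1+C/R.$$
Multiplication by $e^{-ia\mu}$ is bounded on $L^2$ and on $D(A)$. Hence $\Pi_1e^{-ia\mu}(1-\Pi_2)$ has norm $O(1/R)$ on $H^1_0$. By (26),
$$e(t_0)\le C\|\Pi_2\phi^\circ(t_1)\|_1+C/R.$$
We conclude with (25) and the third step. $\square$

### 2.6 Control of the high frequencies

**Proposition 5.** *There is an integer $l_*$ such that the following holds for small $\delta$, with $M=\delta^{-l_*/10}$. If $\phi(0)\in D(A)$ and $\|z(0)\|_1\le\delta$, there is $v\in C_c^\infty(0,T_\delta)$ with*
$$|v|\le3\varepsilon,\qquad\|z(T_\delta)\|_1\le2\delta,\qquad E_M(T_\delta)\le\delta^{2+\theta/3}.$$

**Proof of Proposition 5.** *First step: scales and windows.* Set
$$N_0=\delta^{-3/\kappa},\qquad R_j=N_j^\kappa,\qquad N_{j+1}=N_jR_j,\qquad e_j^2=E_{N_j}-E_{N_{j+1}}.$$
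Then $\sum_j1/R_j\le2\delta^3$. Fix $j_0$ with $(1+\kappa)^{j_0}\ge4/\kappa$, and then $l_*$ so that $M\ge N_{j_0}$.

The *windows of level $j$* are the dyadic subintervals of $[0,T_\delta]$ whose length $\tau_j$ lies in $(R_j^{-40}/2,R_j^{-40}]$. We number them from left to right.

When the solution arrives at the start of a window of level $0$, choose $j_1\ge j_0$ such that $E_{N_{j_1+1}}\le\delta^3$ at that time. By (11), on the whole of this window,
$$E_M\le\sum_{j=j_0}^{j_1}e_j^2+2\delta^3.\tag{27}$$
Inside it, call a window of level $j\in[j_0,j_1]$ *eligible* if its number is even and its ancestors of levels $j-1,\dots,j-j_0+1$ have odd numbers. This definition has two consequences:

- the levels of two nested eligible windows differ by at least $j_0$;
- the eligible windows of level $j$ fill a proportion $2^{-j_0}$ of each window of level $j-j_0$.

*Second step: the control.* Let $\gamma=\delta^{-\theta/2}$. We treat the eligible windows $I$ in the order of their left endpoints $t_I$, the longer first in case of a tie. On such a window, of level $j$, let $v_-$ be the sum of the controls attached to its ancestors.

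If $|v_-(t_I)|>\varepsilon$, we call $I$ *stopped* and set $v_I=0$. Otherwise we call $I$ *active*, and we take $v_I$ from Proposition 4 with
$$N=N_j,\qquad a=v_-(t_I),\qquad\alpha=\alpha_I=\gamma\min(e_I,2\delta),\quad\text{where }e_I=e_j(t_I).$$
Let $v=\sum_Iv_I$. This sum is finite, and each $v_I$ depends only on earlier choices.

On an eligible window $I$ of level $j$, write $v=v_-+v_I+v_+$. By (24) and the separation of levels, $|v_-'|\le R_j$ and $|\int_{t_I}^tv_+|\le N_j^{-2}$. At a given time, consider the shortest active window containing it. This gives
$$|v|\le\varepsilon+R_j\tau_j+4\gamma\delta+N_j^{-1/3}\le3\varepsilon.$$
By Lemma 2, $\|z\|_1\le C\varepsilon$ throughout the construction. So Proposition 4 applies on every active window.

*Third step: dissipation.* Let $t$ be the end of a window of level $0$. By (10) and Proposition 4,
$$\|z(t)\|_1^2+c\sum_{I\subset[0,t]\text{ active}}|I|\,\alpha_Ie_I\le\delta^2+C\varepsilon^3+C\delta^3\le2\delta^2.$$
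By (11), it follows that $\|z\|_1\le2\delta$ at all times. Hence $\alpha_I=\gamma e_I$, and
$$\sum_{I\text{ active}}|I|\,e_I^2\le C\delta^2/\gamma.\tag{28}$$

*Fourth step: stopped windows are rare.* Since $v_I$ has zero mean, $|\int_Iv_Iv_-|\le|I|R_j\tau_j$. Expanding $v^2$ and using (24) and (28), we obtain
$$\int v^2\le C\gamma^2\sum_{I\text{ active}}|I|\,e_I^2+C\delta^3\le C\gamma\delta^2.$$
On a stopped window, $v_+$ has zero mean. So the mean of $v$ on this window has modulus at least $\varepsilon/2$. Let $Z$ be the union of the stopped windows. Summing over the maximal ones, we get
$$|Z|\le4\varepsilon^{-2}\int v^2\le C\delta^{3\theta/2}.$$
Remove from $[0,T_\delta]$ all the dyadic intervals in which $Z$ has proportion greater than $2^{-j_0-1}$. The remaining set $\mathcal U$ satisfies
$$|\mathcal U|\ge T_\delta-2^{j_0+1}|Z|\ge T_\delta/2.$$

*Fifth step: conclusion.* Let $I'$ be a window of level $j-j_0$ that meets $\mathcal U$, where $j_0\le j\le j_1$. The active windows of level $j$ fill a proportion at least $2^{-j_0-1}$ of $I'$. By (11),
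$$\int_{I'}e_j^2\le C\sum_{\substack{I\subset I'\text{ active}\\ \text{of level }j}}|I|\,e_I^2+C|I'|\,\tau_{j-j_0}^{1/2}.$$
Summing over $I'$ and $j$, and using (27) and (28), we find $\int_{\mathcal U}E_M\le C\delta^2/\gamma$.

So $E_M\le C\delta^{2+\theta/2}/T_\delta$ at some time. Let $t_*$ be the start of the window of level $0$ containing this time. By (11), $E_M(t_*)\le\delta^{2+\theta/3}$. The control $v$ vanishes near $t_*$, and we replace it by $0$ after $t_*$. Both $E_0$ and $E_M$ then remain constant. $\square$

### 2.7 Proof of Theorem 1

*First step: reduction of the error.* Let $\psi(0)\in\mathcal S\cap H^1_0$ satisfy $\|\psi(0)-\varphi_1\|_1\le\delta$, with $\delta$ small. We construct $u\in C_c^\infty(0,4T_\delta)$ such that
$$\sup_t\Big(\Big|\int_0^tu\Big|+\|(\psi-\psi_1)(t)\|_1\Big)\le C\delta^{1-\theta},\qquad\|(\psi-\psi_1)(4T_\delta)\|_1\le C\delta^{1+\theta/6}.\tag{29}$$
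By (9) and density, we may assume that $\psi(0)\in\mathcal S\cap D(A)$.

On $(0,T_\delta)$, use a smooth compactly supported control of constant sign such that
$$\mu_{11}\int u=-\operatorname{Im}\langle\psi(0),\varphi_1\rangle.$$
Its $L^1$ norm is $O(\delta)$, so $\|\psi-\psi_1\|_1\le\delta':=C\delta$. We have
$$\frac d{dt}\langle\psi,\psi_1\rangle=iu\big(\mu_{11}+O(\delta)\big),\qquad\operatorname{Re}\langle\psi-\psi_1,\psi_1\rangle=-\tfrac12\|\psi-\psi_1\|^2.$$
Hence $\langle\psi-\psi_1,\psi_1\rangle=O(\delta^2)$ at time $T_\delta$.

Next apply Proposition 5 and then Proposition 2, both with $\delta'$ and with $u=v'$. This takes the time $2T_{\delta'}\le3T_\delta$, after which we set $u=0$. These propositions give the required bound on the modes $k\ge2$. Meanwhile, since $\langle B\varphi_1,\varphi_1\rangle=0$,
$$\frac d{dt}\langle z,\psi_1\rangle=-iv\langle Bz,\psi_1\rangle-iv^2\langle W\phi,\psi_1\rangle=O(\delta^{2-2\theta}).$$
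Together with Lemma 2, this proves (29).

*Second step: iteration.* Repeat the first step with $\delta_0=\delta$ and $\delta_{n+1}=\delta_n^{1+\theta/7}$. For small $\delta$, the total time satisfies
$$4\sum_nT_{\delta_n}\le C_\theta|\log\delta|^{-1/3}<T.$$
We begin with a period of free evolution, so that the successive intervals accumulate exactly at $T$.

The resulting control is smooth on $[0,T)$ and vanishes near $0$. By (29), its primitive has a limit at $T$ and is bounded by $C_\theta\delta^{1-\theta}$. Also by (29), $\psi(t)\to\psi_1(T)$ in $H^1_0$ as $t\to T$.

*Third step: time reversal.* Apply this construction to $\psi(0)=e^{-i\lambda_1T}\overline{\psi_f}$, with $\delta=\|\psi_f-\psi_1(T)\|_1$. Then $e^{-i\lambda_1T}\overline{\psi(T-t)}$ solves (1) with the control $u(T-t)$, and it joins $\varphi_1$ to $\psi_f$. The constant in the bound on the primitive is removed by running the proof with $\theta/2$. $\square$

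## 3 Optimality of the energy space

**Proof of Theorem 2.** Let $\psi^n\to\psi$ be the approximating solutions, with controls $u_n$, and let $v_n=\int_0^tu_n$. By Ascoli's theorem and Proposition 1(b), it suffices to show that $(v_n)$ is equicontinuous.

Suppose that it is not. Along a subsequence, there are $\eta>0$ and times $s_n<t_n$, with a common limit $t_*$, such that $|v_n(t_n)-v_n(s_n)|\ge\eta$. After decreasing $\eta$ and $t_n$ and extracting again, we may assume that
$$\eta\|\mu\|_\infty<2\pi,\qquad|v_n-v_n(s_n)|\le\eta\ \text{ on }[s_n,t_n],\qquad v_n(t_n)-v_n(s_n)=\pm\eta,$$
with a fixed sign.

The function $e^{-i(v_n-v_n(s_n))\mu}\psi^n$ solves (3) on $[s_n,t_n]$ with a control bounded by $\eta$. Its scalar product with each $\varphi_k$ is therefore Lipschitz on this interval, uniformly in $n$. Letting $n\to\infty$, we obtain
$$e^{\mp i\eta\mu}\psi(t_*)=\psi(t_*).$$
Since $\eta\|\mu\|_\infty<2\pi$, this implies $\mu\psi(t_*)=0$, a contradiction. $\square$

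## 4 Global controllability

**Proof of Theorem 3.** The free evolution has period $T_0=2/\pi$. Consider the propagators of (1) over times in $T_0\mathbb N$, with smooth compactly supported controls. Let $\mathcal G$ be their closure in the operator norm of $H^1_0$. It is a closed semigroup. By the product and commutator formulas, the bounded operators $Y$ such that $e^{sY}\in\mathcal G$ for all $s\in\mathbb R$ form a closed real Lie algebra $\mathfrak g$. Its elements are skew-symmetric in $L^2$.

For $u\in C_c^\infty(0,T_0)$, the control $u/n$ has the propagator $1+Y_u/n+O(n^{-2})$, where
$$Y_u=i\int_0^{T_0}u(t)\,e^{iAt}\mu e^{-iAt}\,dt.$$
Repeating it $n$ times shows that $Y_u\in\mathfrak g$. By density, this holds for every $u\in L^1(0,T_0)$.

Let $e_{kj}=\langle\cdot,\varphi_j\rangle\varphi_k$. Taking trigonometric controls, we see that $\mathfrak g+i\mathfrak g$ contains
$$Z_\omega=\sum_{\omega_{kj}=\omega}\mu_{kj}\,e_{kj},\qquad\omega\in\pi^2\mathbb Z\setminus\{0\}.$$
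The equation $k^2-j^2=3$ has only the solution $(2,1)$. Hence $Z_{-\omega_2}=\mu_{12}e_{12}$, and $[Z_{\omega_k},e_{12}]=\mu_{k1}e_{k2}$ for $k\ge3$. By (2), and by taking adjoints, $\mathfrak g+i\mathfrak g$ contains $e_{k2}$ and $e_{2k}$ for every $k\ne2$.

It follows that, for every $K$, $\mathcal G$ contains the group $SU(K)$ that acts on the first $K$ modes and fixes the others. Given $\psi_0\in\mathcal S\cap H^1_0$, some element of this group sends $\psi_0$ to
$$\|\Pi_{[1,K]}\psi_0\|\,\varphi_1+\Pi_{(K,\infty)}\psi_0,$$
which tends to $\varphi_1$ in $H^1_0$ as $K\to\infty$.

A smooth control therefore brings $\psi_0$ arbitrarily close to $\varphi_1$ in $H^1_0$. The second step of Section 2.7, with $T=T_0$, then brings it exactly to $\varphi_1$. We do the same for $\overline{\psi_f}$, reverse time, and concatenate the two trajectories. The only singular instant is the junction. $\square$

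## 5 Conclusion, open problems, perspectives

The space $H^3_{(0)}$ in [4] reflects the choice of $L^2$ controls. The limit imposed by the equation itself is $H^1_0$, and this limit is attained.

We have not settled the following questions.

- Can one take $\theta=0$ in Theorem 1? Linearization leads back to Rudin's problem of Section 1.2.
- Can the control be chosen to depend continuously on the target?
- Does Theorem 3 hold in every time when $\mu$ is constant on no interval?

## Appendix: Trigonometric sums and moment problems

We use Ingham's inequality [17] in the following form. If the real numbers $\sigma_k$ are separated by at least $4\pi/|I|$, then $\int_I|\sum c_ke^{i\sigma_kt}|^2$ is comparable to $|I|\sum|c_k|^2$, with absolute constants. The next two lemmas are standard.

**Lemma 3.** *Let $\eta>0$ and $|I|\le1$. For sums over indices in $[1,K]$,*
$$\int_I\Big|\sum_{k\ne j}c_{kj}e^{i\omega_{kj}t}\Big|^2\le C_\eta K^\eta\sum|c_{kj}|^2,\qquad\int_I\Big|\sum_kc_ke^{i\omega_kt}\Big|^4\le C_\eta K^\eta\|c\|^4.$$

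**Proof of Lemma 3.** By the divisor bound, a nonzero integer has at most $C_\eta K^\eta$ representations as $(k-j)(k+j)$ with $k,j\le K$. Parseval's identity on a period and the Cauchy–Schwarz inequality give the first estimate. The second follows by taking $c_{kj}=c_k\bar c_j$. $\square$

**Lemma 4.** *Let $\eta>0$, $|I|=\tau\le1$ and $d=(d_k)_{2\le k\le K}$ with $d_k\in\mathbb C$. There is $v\in L^\infty(I,\mathbb R)$ such that*
$$\int_Ive^{i\omega_kt}\,dt=d_k\quad(2\le k\le K),\qquad\|v\|_\infty\le C_\eta K^\eta e^{C/\tau^2}\|d\|.$$

**Proof of Lemma 4.** Set $\omega_{-k}=-\omega_k$, and let $f=\sum_{2\le|k|\le K}c_ke^{i\omega_kt}$. We follow Haraux [16]. Choose $k_0=\lceil C/\tau\rceil$ so that Ingham's inequality applies on the middle half $I'$ of $I$ to the frequencies with $|k|>k_0$. Let $h=\tau/(8k_0)$ and
$$H_jf(t)=f(t)-\frac1{2h}\int_{-h}^he^{-i\omega_js}f(t+s)\,ds,\qquad2\le|j|\le k_0.$$
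The operator $H_j$ cancels $c_j$ and multiplies every other coefficient by a number at least $ch^2$. Any product of distinct $H_j$ maps $L^2(I)$ to $L^2(I')$ with norm at most $4^{k_0}$.

Applying all the $H_j$ bounds the coefficients with $|k|>k_0$. We subtract that part of $f$, whose $L^2(I)$ norm is controlled by Parseval's identity. Applying all the $H_j$ but one then bounds each remaining coefficient. Altogether,
$$\|c\|\le e^{C/\tau^2}\|f\|_{L^2(I)}.$$
Since $\|f\|_{L^2}^3\le\|f\|_{L^1}\|f\|_{L^4}^2$, Lemma 3 gives
$$\|c\|\le C_\eta K^\eta e^{C/\tau^2}\|f\|_{L^1(I)}.$$
The real linear form $\operatorname{Re}\sum_{k\ge2}c_ke^{i\omega_kt}\mapsto\operatorname{Re}\sum_{k\ge2}c_kd_k$ is thus bounded for the norm of $L^1(I,\mathbb R)$. By the Hahn–Banach theorem, it is represented by a function $v$ with the required properties. $\square$
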